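\documentclass[oneside,english]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Alt}{\mathrm{Alt}}

\title[Triple products beyond the mixing threshold]{Triple products in symmetric groups beyond the mixing threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Bogolyubov-type theorem with three factors for arbitrary subsets of $S_n$, valid down to exponentially small densities. For $0<\alpha<1$, it shows that the product of any three sets of density at least $e^{-n^{\alpha}}$ contains a coset of a subgroup of order $(n!)^{1-\alpha-o(1)}$, and that such a coset passes within Hamming distance $o(n)$ of every permutation. The sets need not be normal, global or symmetric. By a result of Keevash and Lifshitz, product mixing breaks down at $\alpha=1/3$ even for global sets, and their Bogolyubov theorem uses a number of factors that tends to infinity as $\alpha\to 1$.

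The main step is a theorem on direct products of $N$ nonabelian finite simple groups: the product of three sets of density at least $e^{-cN}$ contains a coset of the product of $(1-\epsilon)N$ of the factors, where $c$ depends only on $\epsilon$. The proof is a density increment argument in which the two outer sets are merged into a single set of pairs.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks what can be said about the product of three large subsets of the symmetric group when nothing is known about them except their sizes. We are interested in densities at which this product is no longer equidistributed. For finite sets $A,X$ we write $\mu_X(A)=|A\cap X|/|X|$, and we omit $X$ when it is the ambient set. Logarithms are natural.

\subsection{Products of few subsets of symmetric groups}

For sets closed under conjugation, two or three factors cover $A_n$ in a very wide range. Larsen and Shalev~\cite{LS} proved that $A^2\supseteq A_n$ for every normal set $A\subseteq S_n$ of density at least $e^{-n^{1/4-\epsilon}}$, and Keller, Lifshitz and Sheinfeld~\cite{KLS} replaced $1/4$ by $2/5$. For conjugacy classes of $A_n$ of size at least $|A_n|^{1-c}$, Dona~\cite{Dona} proved that any three have product $A_n$, and Keller, Lifshitz, Marmor and Sheinfeld~\cite{KLMS} proved that the square of each contains $A_n\setminus\{1\}$.

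Much less is known without normality. The argument of Gowers~\cite{Gowers} and Nikolov and Pyber~\cite{NP} gives $ABC=A_n$ for subsets of $A_n$ of density greater than $(n-1)^{-1/3}$. For sparser sets one has to take into account the \emph{$t$-umvirates}, that is, the cosets of pointwise stabilizers of $t$ points. A set $A\subseteq S_n$ is \emph{$r$-global} if $\mu_U(A)\le r^{2t}\mu(A)$ for all $t$ and all $t$-umvirates $U$. Keevash and Lifshitz used hypercontractivity to obtain the following two results.

\begin{thm}[\cite{KL}]\label{thm:KL}
There exists $c>0$ such that the following hold.
\begin{enumerate}
\item If $A,B,C\subseteq A_n$ are $100$-global and have density at least $e^{-cn^{1/3}}$ in $A_n$, then the number of solutions of $ab=g$ with $(a,b,g)\in A\times B\times C$ is $(1\pm 0.01)|A||B||C|/|A_n|$.
\item If $M<\log n$ is an integer, and $A=A^{-1}\subseteq A_n$ has density $\delta\ge e^{-cn^{1-1/M}}$ in $A_n$, then $A^{8M}$ contains a pointwise stabilizer of density at least $\delta^{5M}$.
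\end{enumerate}
\end{thm}

Part~(1) gives $ABC=A_n$, and it is shown in~\cite{KL} that its exponent $1/3$ is sharp. Part~(2) is an analogue of Bogolyubov's lemma. It applies to sparser sets, but uses at least eight factors, and unboundedly many as the density approaches $e^{-n}$. An earlier result of this type, due to Helfgott and Seress~\cite[Proposition~3.15]{HS}, reaches exponentially small densities with $O(n^5)$ factors. We know of no earlier result that finds large subgroups in a product of three arbitrary sets below the density in part~(1).

\subsubsection{Our results}

We show that three factors produce large subgroups all the way down to density $e^{-cn}$, and that they do so near every permutation. We write $\Alt(X)$ for the group of even permutations supported on $X$.

\begin{thm}\label{thm:main}
For any $\epsilon>0$ there exists $c>0$ such that the following holds. Let $m\ge5$, and let $X_1,\dots,X_N$ be a partition of $[n]$ with $m\le|X_i|\le2m$ for all $i$. Let $A,B,C\subseteq S_n$ have density at least $e^{-cN}$. Then for every $\pi\in S_n$ there exist sets $Y_i\subseteq X_i$ with $\sum_i|Y_i|\ge(1-\epsilon)n$, and a permutation $\pi'$ that agrees with $\pi$ on $\bigcup_iY_i$, such that
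\[
\pi'\cdot\big(\Alt(Y_1)\times\cdots\times\Alt(Y_N)\big)\subseteq ABC.
\]
\end{thm}

Thus, for sets of density $\delta\le 1/2$, a partition into $O_\epsilon(\log(1/\delta))$ parts is fine enough. In terms of the order of the subgroup, we obtain the following.

\begin{thm}\label{thm:order}
For any $\epsilon>0$ and $0<\alpha<1$ there exists $n_0$ such that the following holds for all $n>n_0$. If $A,B,C\subseteq S_n$ have density at least $e^{-n^\alpha}$, then every permutation is within Hamming distance $\epsilon n$ of a coset that is contained in $ABC$ and has size at least $(n!)^{1-\alpha-\epsilon}$.
\end{thm}

Beyond $\alpha=1/2$, exact covering by three factors is false even for global sets. This is shown by the following variant of the product-free sets of Kedlaya~\cite{Kedlaya}.

\begin{prop}\label{prop:example}
For all sufficiently large $n$ there is a $7$-global set $A\subseteq A_n$ of density at least $e^{-3\sqrt n}$ with $A^2\cap A=\emptyset$. In particular, $1\notin AAA^{-1}$.
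\end{prop}

The range $e^{-cn}$ that Theorem~\ref{thm:main} reaches for bounded $m$ is optimal up to the value of $c$. Indeed, the subgroup $S_{n/2}\times S_{n/2}$ has density greater than $2^{-n}$, and it is at distance $n$ from any permutation that exchanges its two orbits.

Our results fall short of a complete picture in two respects. We do not prove that $ABC$ contains a coset of a single alternating group of degree $(1-\epsilon)n$. Nor do we determine the largest exponent for which any three global sets cover $A_n$; by Theorem~\ref{thm:KL} and Proposition~\ref{prop:example}, it lies between $1/3$ and $1/2$.

\subsection{Direct products of simple groups}

Theorem~\ref{thm:main} is deduced from the following statement, whose constants do not depend on the groups involved.

\begin{thm}\label{thm:product}
For any $\epsilon>0$ there exists $K>0$ such that the following holds. Let $G=\Gamma_1\times\cdots\times\Gamma_N$ be a product of nonabelian finite simple groups, and let $A,B,C\subseteq G$ be nonempty. Then $ABC$ contains a coset of $\prod_{i\notin T}\Gamma_i$, for some $T\subseteq[N]$ with
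\[
|T|\le\epsilon N+K\log\frac1{\mu(A)\mu(B)\mu(C)}.
\]
\end{thm}

The dependence on the logarithm of the density is linear. For comparison, Sanders' theorem~\cite{Sanders} finds a subspace of codimension $O(\log^4(2/\mu(A)))$ in the four-fold sumset of a set $A\subseteq\mathbb F_2^N$, which is nontrivial only for $\mu(A)\ge e^{-O(N^{1/4})}$. Theorem~\ref{thm:product} is false for abelian factors, as the subgroup of even weight vectors in $\mathbb F_2^N$ shows.

\subsection{Our methods: A density increment for interleaved products}

For $\Omega\subseteq G^2$ and $B\subseteq G$, write
\[
\Omega\circ B=\{abc:\ (a,c)\in\Omega,\ b\in B\},\qquad \Phi(\Omega,B)=\mu(\Omega)\mu(B).
\]
Then $ABC=(A\times C)\circ B$. We forget that $\Omega$ is a Cartesian product, as in the interleaved products of Gowers and Viola~\cite{GV}. This is what makes an induction on the number of factors possible.

\begin{defn}
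Let $\Gamma,G$ be finite groups, and let $\Omega\subseteq(\Gamma\times G)^2$ and $B\subseteq\Gamma\times G$ be nonempty. A \emph{reduction} of $(\Omega,B)$ consists of sets $R\subseteq\Gamma$, $\Omega'\subseteq G^2$ and $B'\subseteq G$ such that
\[
R\times(\Omega'\circ B')\subseteq\Omega\circ B.
\]
It is \emph{fixing} if $|R|=1$ and \emph{free} if $R=\Gamma$. Its \emph{ratio} is $\Phi(\Omega',B')/\Phi(\Omega,B)$.
\end{defn}

Our main tool says that one can either fix a coordinate and gain density, or free it at a much smaller cost.

\begin{prop}\label{prop:key}
For any $0<\epsilon<1$ there exists $0<\kappa\le1/100$ such that the following holds. If $\Gamma$ is a nonabelian finite simple group and $G$ is any finite group, then every pair $(\Omega,B)$ as above has a fixing reduction of ratio at least $1+\kappa$, or a free reduction of ratio at least $1-\epsilon\kappa$.
\end{prop}

The scheme of removing coordinates one at a time, while tracking a product of two densities whose losses are of second order, is that of Frankl and R\"odl~\cite{FR}. Gaining density by projecting away a coordinate is familiar from the Sauer--Shelah lemma~\cite{Sauer}. The new point is a way to obtain such a gain while the product is held \emph{fixed} in the discarded coordinate.

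\subsubsection*{Sketch of proof for Proposition~\ref{prop:key}}
Consider the fibers of $\Omega$ and $B$ in the coordinate $\Gamma$. If a fiber of $\Omega$ and a fiber of $B$ have densities adding up to more than $1$, then together they produce all of $\Gamma$. Cutting at a random threshold therefore gives a free reduction. Apart from the contribution of very small fibers, its loss is bounded in terms of the \emph{product} of the average deficiencies of the two sets.

If the fibers of $\Omega$ are noticeably deficient, we fix $x,g\in\Gamma$ and keep the fibers that contain a solution $(a,c)$ of $axc=g$. These equations define an expander, so the density increases. If only the fibers of $B$ are deficient, then most fibers of $\Omega$ solve this equation for every $x$ in a short list, and we may keep every fiber of $B$ that meets the list. When $\Gamma$ is large, very small fibers make both gains much larger than the corresponding losses.

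\subsection*{Structure of the paper}
Section~\ref{sec:prelim} collects background results. Section~\ref{sec:reductions} contains the proof of Proposition~\ref{prop:key}. We deduce the three theorems in Section~\ref{sec:proofs}, and we verify Proposition~\ref{prop:example} in Section~\ref{sec:example}.

\section{Preliminaries from the works of Jordan, Maurey, and Gowers--Viola}\label{sec:prelim}

\subsection{Small representations and concentration}
Let $D(\Gamma)$ be the least degree of a nontrivial irreducible complex character of $\Gamma$. If $\Gamma$ is nonabelian and simple, then $D(\Gamma)\ge2$. Moreover, Jordan's theorem on finite linear groups~\cite[Theorem~14.12]{Isaacs} gives the following.

\begin{thm}\label{thm:Jordan}
For any $D$ there exists $J$ such that every nonabelian finite simple group with $D(\Gamma)<D$ has order at most $J$.
\end{thm}

We use Maurey's concentration inequality in the following form.

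\begin{thm}[\cite{Maurey}]\label{thm:Maurey}
There exists $C_0$ such that for all $n$ and all $0<\beta\le1/2$, any two subsets of $S_n$ of density at least $\beta$ are within Hamming distance $C_0\sqrt{n\log(1/\beta)}$ of each other.
\end{thm}

\subsection{The equation $axc=g$}
For $S\subseteq\Gamma^2$ and $x,g\in\Gamma$, write $S\circ x=S\circ\{x\}$ and
\[
t_S(x,g)=\Pr_{a\in\Gamma}\big[(a,x^{-1}a^{-1}g)\in S\big].
\]
Then $g\in S\circ x$ if and only if $t_S(x,g)>0$. For every $x$ we have $\E_g\,t_S(x,g)=\mu(S)$, and hence
\begin{equation}\label{eq:trivial}
\mu(S\circ x)\ge\mu(S).
\end{equation}
Estimates like the next one underlie the mixing of interleaved products~\cite{GV}. We include the proof.

\begin{lem}\label{lem:variance}
Let $\Gamma$ be a nontrivial finite group and let $S\subseteq\Gamma^2$ have density $p$. Then
\[
\E_{x,g}\,t_S(x,g)^2\le p^2+\frac{p(1-p)}{D(\Gamma)^2}.
\]
\end{lem}

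\begin{proof}
Let $F(a,e)=1_S(a,e^{-1})$. Expand the square using two independent variables $a$ and $ah$, and substitute $e=g^{-1}ax$. This gives
\[
\E_{x,g}\,t_S(x,g)^2=\E_{a,e,h,x}\,F(a,e)F(ah,ex^{-1}hx)=\langle PF,F\rangle,
\]
where $P$ is the average of the elements $(h,x^{-1}hx)$ in the right regular representation of $\Gamma^2$. Let $\rho,\rho'$ be irreducible representations of $\Gamma$, with characters $\chi,\chi'$. By Schur's lemma, $P$ acts on $\rho\otimes\rho'$ as
\[
\E_h\Big[\frac{\chi'(h)}{\chi'(1)}\rho(h)\Big]\otimes \mathrm{Id}.
\]
This is the scalar $\chi(1)^{-2}$ if $\chi'=\overline\chi$, and is zero otherwise. So $P$ fixes the constants and has norm at most $D(\Gamma)^{-2}$ on their orthogonal complement. Finally, $F$ has mean $p$ and variance $p(1-p)$.
\end{proof}

\section{From deficient fibers to density increments}\label{sec:reductions}

In this section we prove Proposition~\ref{prop:key}. Fix a nonabelian finite simple group $\Gamma$, a finite group $G$, and nonempty sets $\Omega\subseteq(\Gamma\times G)^2$ and $B\subseteq\Gamma\times G$. For $\omega\in G^2$ and $y\in G$, denote the corresponding fibers by $\Omega_\omega\subseteq\Gamma^2$ and $B_y\subseteq\Gamma$.

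Let $S$ be the fiber through a uniformly random element of $\Omega$, and put $p=\mu(S)$. Independently, let $q$ be the density of the fiber through a uniformly random element of $B$. For every function $\varphi$ with $\varphi(\emptyset)=0$ we have
\begin{equation}\label{eq:bias}
\frac{\E_\omega\,\varphi(\Omega_\omega)}{\mu(\Omega)}=\E\,\frac{\varphi(S)}{p},
\end{equation}
and similarly for $B$. Define the \emph{deficiencies} $\Delta_\Omega=\E[1-p]$ and $\Delta_B=\E[1-q]$.

\subsection{Free reductions}

\begin{lem}\label{lem:free}
For every $\xi>0$ there is a free reduction of ratio at least
\[
1-\Pr[p<\xi]-\Pr[q<\xi]-\xi^{-2}\Delta_\Omega\Delta_B.
\]
\end{lem}

\begin{proof}
For $0<\theta<1$, let
\[
\Omega'=\{\omega:\mu(\Omega_\omega)>\theta\},\qquad B'=\{y:\mu(B_y)>1-\theta\}.
\]
Let $\omega\in\Omega'$, $y\in B'$ and $g\in\Gamma$. The pairs $(a,c)\in\Gamma^2$ with $a^{-1}gc^{-1}\in B_y$ form a set of density $\mu(B_y)>1-\theta$, which must meet $\Omega_\omega$. Hence $\Omega_\omega\circ B_y=\Gamma$, and $(\Gamma,\Omega',B')$ is a free reduction.

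Choose $\theta$ uniformly at random. The probability that $\omega\in\Omega'$ and $y\in B'$ is $(\mu(\Omega_\omega)+\mu(B_y)-1)_+$. By~\eqref{eq:bias}, the expected ratio is
\[
\E\,\frac{(p+q-1)_+}{pq}=\E\Big(1-\frac{(1-p)(1-q)}{pq}\Big)_+.
\]
The last integrand is at least $1-1_{p<\xi}-1_{q<\xi}-\xi^{-2}(1-p)(1-q)$, and $p,q$ are independent. The lemma follows.
\end{proof}

\subsection{Fixing reductions}\label{subsec:fixing}

For a list $\mathbf x=(x_1,\dots,x_k)\in\Gamma^k$ and $g\in\Gamma$, set
\[
\Omega(\mathbf x,g)=\{\omega:\ g\in\Omega_\omega\circ x_i\text{ for all }i\},\qquad
B(\mathbf x)=\{y:\ x_i\in B_y\text{ for some }i\}.
\]
Then $(\{g\},\Omega(\mathbf x,g),B(\mathbf x))$ is a fixing reduction. Put
\[
u(\mathbf x)=\frac{\E_g\,\mu(\Omega(\mathbf x,g))}{\mu(\Omega)},\qquad v(\mathbf x)=\frac{\mu(B(\mathbf x))}{\mu(B)}.
\]
By~\eqref{eq:bias},
\begin{equation}\label{eq:uv}
u(\mathbf x)=\E\,\frac{\mu\big(\bigcap_i S\circ x_i\big)}{p},\qquad
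\E_{\mathbf x\in\Gamma^k}\,v(\mathbf x)=\E\,\frac{1-(1-q)^k}{q}.
\end{equation}

For the rest of this subsection, let $0<\kappa\le1/100$ and assume that every fixing reduction has ratio less than $1+\kappa$. Averaging over $g$ gives
\begin{equation}\label{eq:nogain}
u(\mathbf x)v(\mathbf x)\le1+\kappa\qquad\text{for every list }\mathbf x.
\end{equation}
For lists of length one, $u(x)\ge1$ by~\eqref{eq:trivial}, and $\E_xv(x)=1$. Consequently,
\begin{equation}\label{eq:v}
v(x)\le1+\kappa\quad\text{for all }x,\qquad \E_x(1-v(x))_+=\E_x(v(x)-1)_+\le\kappa.
\end{equation}

\begin{lem}\label{lem:w}
If $w\colon\Gamma\to[0,M]$ satisfies $u(x)\ge1+w(x)$ for all $x$, then $\E w\le(M+1)\kappa$.
\end{lem}

\begin{proof}
By~\eqref{eq:nogain} and~\eqref{eq:v},
\[
1+\kappa\ge\E[(1+w)v]=1+\E w-\E[w(1-v)]\ge1+\E w-M\kappa.\qedhere
\]
\end{proof}

We first show that both deficiencies are of order $\kappa$.

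\begin{lem}\label{lem:deficiency}
We have $\Delta_\Omega\le3\kappa$ and $\Delta_B\le8\kappa$.
\end{lem}

\begin{proof}
For $t\in[0,1]$ we have $1_{t>0}\ge t+(t-t^2)$. Hence $u\ge1+w$, where
\[
w(x)=\E_S\,\frac{\E_g[t_S(x,g)-t_S(x,g)^2]}{p}\in[0,1].
\]
As $D(\Gamma)\ge2$, Lemma~\ref{lem:variance} gives $\E w\ge\frac34\Delta_\Omega$. Lemma~\ref{lem:w} now yields $\Delta_\Omega\le\frac83\kappa$.

Next consider lists of length two. By~\eqref{eq:trivial},
\[
\mu\big((S\circ x_1)\cap(S\circ x_2)\big)\ge(2p-1)_+\ge p(2p-1).
\]
By~\eqref{eq:uv}, $u(x_1,x_2)\ge1-2\Delta_\Omega\ge1-6\kappa$ for all $x_1,x_2$, while $\E\,v(x_1,x_2)=1+\Delta_B$. Thus~\eqref{eq:nogain} gives $1+\Delta_B\le(1+\kappa)/(1-6\kappa)\le1+8\kappa$.
\end{proof}

When $\Gamma$ is large, the very small fibers have much less mass than this.

\begin{lem}\label{lem:tiny}
Let $k\ge20$ be an integer and let $\xi=1/(32k)$. If $D(\Gamma)\ge4k^2$, then
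\[
\Pr[p<\xi]\le\frac{\kappa}{2k}\qquad\text{and}\qquad\Pr[q<\xi]\le\frac{9\kappa}{k}.
\]
\end{lem}

\begin{proof}
Write $D=D(\Gamma)$, and note that $D^{-2}\le\xi$.

\medskip\noindent\emph{Step 1: The fibers of $\Omega$.}
Suppose that $S$ has density $0<p<\xi$. Lemma~\ref{lem:variance} gives $\E_{x,g}t_S^2\le2\xi p$. So $\E_gt_S(x,g)^2\le4\xi p$ for at least half of all $x$. For each such $x$, the Cauchy--Schwarz inequality gives
\[
\mu(S\circ x)\ge\frac{p^2}{4\xi p}=8kp.
\]
Let
\[
w(x)=(8k-1)\Pr_S\big[p<\xi\text{ and }\mu(S\circ x)\ge8kp\big],\qquad M=(8k-1)\Pr[p<\xi].
\]
Then $0\le w\le M$ and $\E w\ge M/2$, and $u\ge1+w$ by~\eqref{eq:trivial} and~\eqref{eq:uv}. Lemma~\ref{lem:w} gives $M/2\le(M+1)\kappa$. Hence $M\le3\kappa$, which implies the first assertion.

\medskip\noindent\emph{Step 2: The fibers of $B$.}
For $\mathbf x\in\Gamma^k$, let
\[
z(\mathbf x)=\Pr_{S,g}\big[g\notin S\circ x_i\text{ for some }i\big].
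\]
Since $p\le1$, we have $u(\mathbf x)\ge1-z(\mathbf x)$ by~\eqref{eq:uv}. If $p\ge\xi$, then Lemma~\ref{lem:variance} and Chebyshev's inequality give $\Pr_{x,g}[t_S(x,g)=0]\le(1-p)/(D^2\xi)$. By a union bound, Step~1 and Lemma~\ref{lem:deficiency},
\[
\E z\le\Pr[p<\xi]+\frac{k\Delta_\Omega}{D^2\xi}\le\frac{\kappa}{2k}+\frac{6\kappa}{k^2}\le\frac\kappa k.
\]
Also $v(\mathbf x)\le\sum_iv(x_i)\le2k$ by~\eqref{eq:v}. Therefore~\eqref{eq:nogain} gives
\[
\E\,v(\mathbf x)\le\E[uv]+\E[zv]\le1+3\kappa.
\]
On the other hand, $(1-(1-q)^k)/q$ is always at least $1$, and for $q<\xi$ it is at least $k-\binom k2q\ge k/2$. By~\eqref{eq:uv}, we obtain $(k/2-1)\Pr[q<\xi]\le3\kappa$, which implies the second assertion.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $k=\lceil20/\epsilon\rceil$, and let $J$ be given by Theorem~\ref{thm:Jordan} for $D=4k^2$. Set
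\[
\xi_1=\frac1{32k},\qquad\xi_2=J^{-2},\qquad\kappa=\frac{\epsilon}{48}\min(\xi_1,\xi_2)^2.
\]
Suppose that every fixing reduction has ratio less than $1+\kappa$, so that Section~\ref{subsec:fixing} applies. By Lemma~\ref{lem:deficiency},
\[
\xi_j^{-2}\Delta_\Omega\Delta_B\le24\kappa^2\xi_j^{-2}\le\epsilon\kappa/2\qquad\text{for }j=1,2.
\]
If $D(\Gamma)\ge4k^2$, Lemma~\ref{lem:tiny} gives $\Pr[p<\xi_1]+\Pr[q<\xi_1]\le10\kappa/k\le\epsilon\kappa/2$. Otherwise $|\Gamma|\le J$, so every nonempty fiber has density at least $\xi_2$, and $\Pr[p<\xi_2]=\Pr[q<\xi_2]=0$. In either case, Lemma~\ref{lem:free} provides a free reduction of ratio at least $1-\epsilon\kappa$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:order}, and \ref{thm:product}}\label{sec:proofs}

We assume throughout that $\epsilon<1$.

\subsection{Iterating the reductions}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
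Let $\kappa$ be given by Proposition~\ref{prop:key} with $\epsilon/4$ in place of $\epsilon$. Start from $\Omega=A\times C$ and $B$, and write $\Phi(\Omega,B)=e^{-L}$. Apply the proposition to remove $\Gamma_1,\dots,\Gamma_N$ in turn. All the ratios are positive, so the sets remain nonempty. We end with the trivial group, where $\Phi=1$.

Let $T$ be the set of steps at which a fixing reduction was used. Composing the inclusions in the definition of a reduction, we find that $ABC\supseteq R_1\times\cdots\times R_N$, where $R_i$ is a single element for $i\in T$ and $R_i=\Gamma_i$ otherwise. This is a coset of $\prod_{i\notin T}\Gamma_i$. Multiplying the ratios gives
\[
1\ge e^{-L}(1+\kappa)^{|T|}(1-\epsilon\kappa/4)^N\ge\exp\big(-L+\kappa|T|/2-\epsilon\kappa N/2\big).
\]
Hence $|T|\le\epsilon N+2L/\kappa$.
\end{proof}

\subsection{Passing to the symmetric group}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
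Let $K$ be given by Theorem~\ref{thm:product} with $\epsilon/4$ in place of $\epsilon$. Choose $c>0$ with $5C_0\sqrt{2c}+12Kc\le\epsilon/2$, and put $\delta=e^{-cN}$. If $\delta>1/2$, then $AB=S_n$ and there is nothing to prove. So assume that $\delta\le1/2$.

\medskip\noindent\emph{Step 1: Choosing cosets that nearly close up at $\pi$.}
Let $H=\prod_i\Alt(X_i)$. Choose $g_2\in S_n$ with $\mu_H(g_2^{-1}C)\ge\delta$. The functions
\[
g\mapsto\mu_H(\pi^{-1}Ag)\qquad\text{and}\qquad g\mapsto\mu_H(g^{-1}Bg_2)
\]
on $S_n$ take values in $[0,1]$ and have mean at least $\delta$. So each of them is at least $\delta/2\ge\delta^2$ on a set of density at least $\delta^2$. By Theorem~\ref{thm:Maurey}, we can choose $g_1$ in the first set and $g_1'$ in the second so that the support $Z$ of $\tau=g_1^{-1}g_1'$ satisfies
\[
|Z|\le C_0\sqrt{2cNn}\le C_0\sqrt{2c}\,n.
\]
The sets $A'=H\cap\pi^{-1}Ag_1$, $B'=H\cap(g_1')^{-1}Bg_2$ and $C'=H\cap g_2^{-1}C$ have density at least $\delta^2$ in $H$, and
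\[
\pi^{-1}ABC\supseteq A'\tau B'C'.
\]

\medskip\noindent\emph{Step 2: Applying Theorem~\ref{thm:product}.}
Let $I=\{i:|X_i\setminus Z|\ge5\}$ and $G=\prod_{i\in I}\Alt(X_i\setminus Z)\le H$. Then $G$ commutes with $\tau$. For independent uniform $h_0,h_1,h_2\in H$, the sets
\[
A''=G\cap h_0^{-1}A',\qquad B''=G\cap B'h_1^{-1},\qquad C''=G\cap h_1C'h_2^{-1}
\]
satisfy
\[
\E\big[\mu_G(A'')\mu_G(B'')\mu_G(C'')\big]=\mu_H(A')\mu_H(B')\mu_H(C')\ge e^{-6cN}.
\]
Fix $h_0,h_1,h_2$ for which the product of these densities is at least $e^{-6cN}$. By Theorem~\ref{thm:product}, there are $h\in G$ and $T\subseteq I$, with $|T|\le(\epsilon/4+6Kc)N$, such that $A''B''C''\supseteq h\prod_{i\in I\setminus T}\Alt(X_i\setminus Z)$. Hence
\[
\pi^{-1}ABC\supseteq h_0\tau A''B''C''h_2\supseteq\sigma\prod_{i\in I\setminus T}\Alt(V_i),
\]
where $\sigma=h_0\tau hh_2$ and $V_i=h_2^{-1}(X_i\setminus Z)\subseteq X_i$.

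\medskip\noindent\emph{Step 3: Choosing the coset representative.}
Write $z_i=|X_i\cap Z|$, and let $i\in I\setminus T$. Since $\sigma(V_i)=h_0(X_i\setminus Z)\subseteq X_i$, the set $V_i\cap\sigma(V_i)$ has at least $|X_i|-2z_i$ points. Choose a permutation $\rho_i$ of $V_i$ that agrees with $\sigma^{-1}$ on this set. If $z_i=0$, then $\sigma$ acts on $X_i$ as $h_0hh_2$ does, so $\rho_i$ is even. If $z_i\ge1$, we can make $\rho_i$ even by changing at most two of its values. In both cases, the set $Y_i$ of points of $V_i$ fixed by $\sigma\rho_i$ satisfies $|Y_i|\ge|X_i|-4z_i$.

Put $Y_i=\emptyset$ for all other $i$, and let $\pi'=\pi\sigma\prod_{i\in I\setminus T}\rho_i$. Then $\pi'$ agrees with $\pi$ on $\bigcup_iY_i$, and $\pi'\prod_i\Alt(Y_i)\subseteq ABC$. For $i\notin I$ we have $5\le|X_i|\le z_i+4$, so $|X_i|\le5z_i$. Using $mN\le n$, we conclude that
\[
n-\sum_i|Y_i|\le5|Z|+2m|T|\le\big(5C_0\sqrt{2c}+\epsilon/2+12Kc\big)n\le\epsilon n.\qedhere
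\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Let $c$ be given by Theorem~\ref{thm:main} with $\epsilon/2$ in place of $\epsilon$. Apply that theorem to a partition of $[n]$ into $N=\lceil n^\alpha/c\rceil$ parts whose sizes differ by at most one. Let $s=\sum_i|Y_i|\ge(1-\epsilon/2)n$. By the bound $j!\ge(j/e)^j$ and the convexity of $x\log x$, the resulting coset has size at least
\[
2^{-N}\prod_i|Y_i|!\ge2^{-N}\Big(\frac{s}{eN}\Big)^{s}\ge(n!)^{(1-\epsilon/2)(1-\alpha)-o(1)}.
\]
This is at least $(n!)^{1-\alpha-\epsilon}$ for large $n$. The coset contains $\pi'$, which is within distance $\epsilon n$ of $\pi$.
\end{proof}

\section{A global product-free set}\label{sec:example}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
Let $s=\lceil\sqrt n\rceil$. Split $[n]=X\sqcup Y$ with $|X|=\lfloor n/2\rfloor$, and choose $I\subseteq Y$ and $J\subseteq X$, both of size $s$. Let $A^*$ be the set of all $\sigma\in S_n$ with
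\[
\sigma(I)\subseteq X,\qquad\sigma(X)\cap J=\emptyset,\qquad|\sigma(I)\cap J|=1,
\]
and let $A=A^*\cap A_n$. If $\sigma,\tau\in A$, then $\tau\sigma(I)\subseteq\tau(X)$ misses $J$, so $\tau\sigma\notin A$. Since $A^*$ is invariant under right multiplication by a transposition of $X$, we have $|A|=|A^*|/2$.

\medskip\noindent\emph{Density.}
A random permutation sends a given point of $I$ to a given point of $J$ with probability $1/n$. Now expose the images of the other points of $I$, and then the preimages of the other points of $J$. For large $n$, each image lies in $X\setminus J$, and each preimage lies in $Y\setminus I$, with conditional probability at least $1/3$. Hence $\mu(A)\ge9^{-s}/(2n)\ge e^{-3\sqrt n}$.

\medskip\noindent\emph{Globalness.}
Let $(P_1,P_2,P_3)=(I,Y\setminus I,X)$ and $(Q_1,Q_2,Q_3)=(J,X\setminus J,Y)$. Membership of $\sigma$ in $A^*$ depends only on the numbers $n_{ij}=|\sigma(P_i)\cap Q_j|$. For $\sigma\in A^*$ we have $n_{ij}\le3|P_i||Q_j|/n$. Indeed, $n_{11}=1\le s^2/n$, and in every other case one of $P_i,Q_j$ has at least $n/3$ points.

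Consider a $t$-umvirate $U$, with $t\ge1$, that prescribes $t_{ij}$ pairs in $P_i\times Q_j$. Let $t_i$ and $t'_j$ be the row and column sums of $(t_{ij})$, and let $(a)_b$ denote the falling factorial. Since $(a)_b\ge(a/e)^b$ for $b\le a$, a uniformly random permutation with given numbers $n_{ij}$ lies in $U$ with probability
\[
\frac{\prod_{i,j}(n_{ij})_{t_{ij}}}{\prod_i(|P_i|)_{t_i}\prod_j(|Q_j|)_{t'_j}}
\le\prod_{i,j}\Big(\frac{e^2n_{ij}}{|P_i||Q_j|}\Big)^{t_{ij}}\le\Big(\frac{3e^2}{n}\Big)^t.
\]
Thus $\mu_A(U)\le2(3e^2/n)^t$. As $\mu(U)\ge n^{-t}$, we obtain $\mu_U(A)\le2(3e^2)^t\mu(A)\le7^{2t}\mu(A)$.
\end{proof}

\end{document}
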